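\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\caH}{\mathcal H}
\newcommand{\ed}{\mathrm e}
\newcommand{\iu}{\mathrm i}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title[AC Dirac spectrum of open spin manifolds]{Absolutely continuous Dirac spectrum of open spin manifolds with topologically non-trivial ends}
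\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the open spin manifolds whose Dirac operator has absolutely continuous spectrum for every complete metric. The $\alpha$-invariants of the ends bound the multiplicity from below at almost every energy, and generic complete metrics attain the bound. The proof uses Wold decompositions, with and without an odd time-reversal symmetry, to count the scattering channels of an end about whose geometry nothing is assumed.
\end{abstract}

\maketitle

\section{Introduction}

On a closed spin manifold the index theorem forces harmonic spinors, and a generic metric has no more of them than it must \cite{ADH}. On an open manifold topology can force spectrum at all energies. By Roe's partitioned manifold index theorem \cite{Roe,Higson}, the Dirac spectrum of every complete metric is $\R$ if a closed hypersurface with non-zero $\hat A$-genus cuts the manifold in two. There is also a $KO$-valued version \cite{Zeidler}. These arguments work modulo compact operators, so they say nothing about the spectral type. To our knowledge, results on the spectral type have always required control of the geometry at infinity, such as cylindrical ends \cite{Melrose}, cusps \cite{Bar,Moroianu}, or closeness to a reference metric \cite{BoldtGuneysu}.

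This leaves open which manifolds have absolutely continuous Dirac spectrum for \emph{every} complete metric, and with what multiplicity. The problem is not perturbative: an irregular metric acts like strong disorder, and can trap waves at all energies. In this paper we solve it for all open spin manifolds, including those of infinite topological type. Either every complete metric has absolutely continuous spectrum on all of $\R$, or some complete metric has pure point spectrum. The least possible multiplicity is given by an explicit topological formula.

The key idea comes from topological insulators. Asch, Bourget and Joye \cite{ABJ} showed that a unitary with non-zero index is a trace class perturbation of one that contains a shift, and Bols and Cedzich \cite{BC} proved the analogous Wold decomposition for the $\Z_2$-index of an odd time-reversal symmetry. These results yield absolutely continuous edge spectrum \cite{BW,BC,DSZ,BeckerYang}. In dimensions $2$ and $3$ modulo $8$ the quaternionic structure of the spinor bundle is such a symmetry, and the $\Z_2$-index turns out to be the $\alpha$-invariant of the end. We combine the Wold decompositions with asymptotic projections as in \cite{DaviesSimon} to obtain an index theorem for each end at almost every energy. This allows the contributions of different ends to be added. The odd channel found in this way is known in disordered wires as the perfectly conducting channel \cite{AndoSuzuura,SadelSB}. For the converse we insert long thin necks, in the spirit of \cite{SimonSpencer}, and use a trace inequality of Voiculescu \cite{Voiculescu}.

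\section{Setup and Results}

\subsection{Dirac spectrum of open spin manifolds}

Let $M$ be a connected non-compact manifold without boundary, of dimension $n\ge2$, with a fixed spin structure. For a complete metric $g$ let $D_g$ be the Dirac operator on complex spinors. For a self-adjoint operator $D$ we write $m_D(\lambda)\in\N_0\cup\{\infty\}$ for the multiplicity function of its absolutely continuous part. It is defined for Lebesgue almost every $\lambda$.

A closed spin manifold $N$ of dimension $n-1$ has an \textbf{$\alpha$-invariant} $\alpha(N)\in KO_{n-1}$, see \cite[Section II.7]{LM}. If $n\equiv1 \bmod 4$ it is determined by $\hat A(N)$. If $n\equiv2\bmod 8$ it is the parity of $\dim_\C\ker D_N$, and if $n\equiv3\bmod8$ it is the parity of $\frac12\dim_\C\ker D_N$. In the other dimensions it vanishes. Set
\begin{equation}
w(N):=\begin{cases}
\frac12|\hat A(N)| & \text{if } n\equiv 1 \bmod 4,\\
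1 & \text{if } n\equiv 2,3 \bmod 8 \text{ and } \alpha(N)\ne0,\\
0 & \text{otherwise.}
\end{cases}
\end{equation}
A \textbf{compact domain} is a compact submanifold $K\subset M$ of codimension zero with smooth boundary. We define the \textbf{channel number} of $M$ by
\begin{equation}\label{eq:nu}
\nu(M):=\sup_K\ \sum_{\Omega} w(\partial\Omega)\in[0,\infty],
\end{equation}
where $K$ runs over the compact domains and $\Omega$ over the components of $M\setminus K$. It depends only on the manifold and its spin structure.

We give the set $\mathcal M$ of complete metrics on $M$ the topology of smooth convergence on compact sets. It is a Baire space, see Section \ref{sec:generic}. Our main result reads as follows.

\begin{thm}\label{thm:main}\mbox{}
\begin{enumerate}
\item For every $g\in\mathcal M$ we have $m_{D_g}(\lambda)\ge\nu(M)$ for almost every $\lambda\in\R$.
\item For all $g$ in a residual subset of $\mathcal M$ we have $m_{D_g}(\lambda)=\nu(M)$ for almost every $\lambda\in\R$.
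\item If $\nu(M)=0$, then there is $g\in\mathcal M$ with $\sigma_\ess(D_g)\subset\{0\}$.
\end{enumerate}
\end{thm}

Since an operator with countable spectrum has pure point spectrum, we obtain a dichotomy.

\begin{cor}
If $\alpha(\partial\Omega)\neq0$ for some component $\Omega$ of the complement of some compact domain, then $\sigma_\ac(D_g)=\R$ for every complete metric $g$. Otherwise $M$ has a complete metric with pure point Dirac spectrum.
\end{cor}

\begin{remark}\mbox{}
\begin{itemize}
\item B\"ar \cite{Bar} proved that a hyperbolic manifold of finite volume has Dirac spectrum $\R$ if the spin structure is trivial along some cusp, and discrete spectrum otherwise. For $n=2,3$ the number of such cusps is $\nu(M)$, so each of them contributes an absolutely continuous channel for \emph{every} complete metric. For $n\ge4$ a torus has $\alpha=0$. If all cusps are toral, a generic complete metric then has no absolutely continuous spectrum.
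\item We have $\nu(\R\times K3)=2$. A surface with infinitely many ends of the form $\R_+\times S^1$ that carry the non-bounding spin structure has $\nu=\infty$.
\item Singular spectrum is not excluded in (1) and (2). We also do not decide whether the point $0$ can always be removed in (3).
\end{itemize}
\end{remark}

\subsection{An index theorem at almost every energy}\label{sec:channels}

The lower bound in Theorem \ref{thm:main} is a special case of a result for general operators. In this subsection $M$ is any complete Riemannian manifold and $S$ is a Hermitian vector bundle over it. Let $D$ be a symmetric first order differential operator on $S$ with smooth coefficients, and define its symbol by $\sigma(dh)=\iu[D,h]$. We assume that $D$ is of \textbf{Dirac type}, i.e.\ $\sigma(\xi)^2=|\xi|^2$. There is no condition on the curvature, the injectivity radius, or the growth of the zeroth order term. The operator $D$ is essentially self-adjoint on $C_c^\infty(M,S)$, and $\ed^{\iu tD}$ propagates with speed at most one \cite{Chernoff}. An \textbf{odd time-reversal symmetry} of $D$ is a smooth fibrewise anti-unitary map $\tau$ of $S$ with $\tau^2=-1$ and $\tau D=D\tau$. It anticommutes with $\sigma(\xi)$.

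A \textbf{lead} $\Omega\subset M$ is the interior of a closed subset which is a submanifold of codimension zero with compact smooth boundary $N$. Let $r$ be the signed distance to $N$, positive in $\Omega$. Then $\Gamma:=\sigma(dr)|_N$ is a grading of $S|_N$. Choose a symmetric first order operator $B$ on $S|_N$ that has symbol $\sigma|_{T^*N}$, anticommutes with $\Gamma$, and commutes with $\tau$ if there is one. Such a \textbf{boundary operator} exists by averaging, and it is elliptic. Let $p$ and $q$ be the dimensions of the eigenspaces of $\Gamma$ in $\ker B$ for the eigenvalues $+1$ and $-1$. We put
\begin{equation}
\ind(\Omega):=p-q,\qquad\text{and, in the presence of $\tau$,}\qquad \ind_2(\Omega):=p \bmod 2\in\{0,1\}.
\end{equation}
In the presence of $\tau$ we have $p=q$. Proposition \ref{prop:index} shows in particular that these indices do not depend on $B$.

Let $P_\Omega$ be multiplication by the indicator function of $\Omega$. By Lemma \ref{lem:asymptotic} the limits
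\begin{equation}\label{eq:asymptotic}
P^\pm_\Omega:=\slim_{t\to\pm\infty}\ed^{\iu tD}P_\Omega\,\ed^{-\iu tD}P_\ac(D)
\end{equation}
exist and are projections commuting with $D$. Their ranges consist of the absolutely continuous states that leave, respectively arrive, through $\Omega$. Let $n^\pm_\Omega(\lambda)$ be the multiplicity function of $D$ on $\Ran P_\Omega^\pm$. These are the numbers of \textbf{outgoing and incoming channels} of the lead.

\begin{thm}\label{thm:channels}
For every lead $\Omega$ and almost every $\lambda\in\R$:
\begin{enumerate}
\item There is $k\in\N_0\cup\{\infty\}$, depending on $\lambda$, with $n^\pm_\Omega(\lambda)=k+\max\{\pm\ind(\Omega),0\}$.
\item If $D$ has an odd time-reversal symmetry, then $n^+_\Omega(\lambda)=n^-_\Omega(\lambda)$, and this number is infinite or congruent to $\ind_2(\Omega)$ modulo $2$.
\end{enumerate}
Moreover, if $\Omega_1,\dots,\Omega_l$ are the components of the complement of a compact domain, then
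\begin{equation}\label{eq:sum}
m_D(\lambda)=\sum_i n^+_{\Omega_i}(\lambda)=\sum_i n^-_{\Omega_i}(\lambda).
\end{equation}
\end{thm}

Averaging the two sums in \eqref{eq:sum} gives

\begin{cor}\label{cor:lower}
Almost everywhere $m_D\ge\frac12\sum_i|\ind(\Omega_i)|$. If $D$ has an odd time-reversal symmetry, then almost everywhere $m_D\ge\#\{i:\ind_2(\Omega_i)=1\}$.
\end{cor}

\begin{remark}\mbox{}
\begin{itemize}
\item The indices depend only on the symbol of $D$ and on $\tau$. Theorem \ref{thm:main}(1) therefore survives the addition of any smooth real scalar potential, however fast it grows.
\item On an oriented manifold of dimension $4k+1$, the odd signature operator \cite{APS} is of Dirac type. Its square is the Hodge Laplacian on even forms, and $\ind(\Omega)=\pm\operatorname{sign}(\partial\Omega)$. If this signature is non-zero for some lead, then the Hodge Laplacian of every complete metric has absolutely continuous spectrum $[0,\infty)$. An example is $\R\times\C P^2$.
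\end{itemize}
\end{remark}

\section{Proof of the classification}

Here we derive Theorem \ref{thm:main} from Corollary \ref{cor:lower}.

\subsection{Boundary operators and the lower bound}\label{sec:spin}

We recall some standard facts \cite{LM,Friedrich}. Let $N=\partial\Omega$, and let $c$ denote Clifford multiplication, so that $\Gamma=\iu c(dr)$.

If $n$ is odd, then $S|_N$ is the spinor bundle of $N$, and $\Gamma$ is its chirality up to a sign. If $n$ is even, then $S|_N$ consists of two copies of the spinor bundle of $N$, which $\Gamma$ interchanges. We take $B=\sum_jc(e_j)\nabla^N_{e_j}$, where $(e_j)$ is an orthonormal frame of $N$ and $\nabla^N$ is the intrinsic spin connection. Up to the unitary factor $\pm c(dr)$ this is $D_N$ for odd $n$ and $D_N\oplus(-D_N)$ for even $n$. Hence $\ind(\Omega)=\pm\hat A(N)$ if $n\equiv1\bmod4$.

If $n\equiv2,3\bmod8$, the spinor module has a quaternionic structure commuting with Clifford multiplication \cite[Section 1.7]{Friedrich}. It defines an odd time-reversal symmetry of $D_g$ that commutes with $B$. We have $p=\dim\ker D_N$ for $n\equiv2$, and $p=\frac12\dim\ker D_N$ for $n\equiv3$. In both cases $\ind_2(\Omega)=\alpha(N)$.

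Corollary \ref{cor:lower} thus gives $m_{D_g}\ge\sum_\Omega w(\partial\Omega)$ almost everywhere, for each compact domain. Applying this to a sequence of domains that realises the supremum in \eqref{eq:nu} proves Theorem \ref{thm:main}(1). \hfill\qedsymbol

\medskip

For later use we note that the Dirac operator of a warped product $dr^2+a(r)^2\gamma$ on $\R\times N$ is unitarily equivalent to
\begin{equation}\label{eq:warped}
-\iu\Gamma\partial_r+a(r)^{-1}B\qquad\text{on } L^2(\R,L^2(N,S|_N)),
\end{equation}
where $B$ is the boundary operator of the metric $\gamma$, see \cite{Bar}.

\subsection{Cuts with minimal kernel}

\begin{thm}[Ammann, Dahl and Humbert \cite{ADH}]\label{thm:ADH}
A closed connected spin manifold $N$ has a metric for which $\dim_\C\ker D_N$ equals $|\hat A(N)|$ if $\dim N\equiv0\bmod4$, equals $1$ if $\dim N\equiv1\bmod8$ and $\alpha(N)\neq0$, equals $2$ if $\dim N\equiv2\bmod8$ and $\alpha(N)\ne0$, and equals $0$ otherwise.
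\end{thm}

For the circle this is an explicit computation. By Section \ref{sec:spin}, such a metric has $\dim\ker B=2w(N)$.

\begin{lem}\label{lem:cuts}
There are compact domains $K_j\subset\operatorname{int}K_{j+1}$ exhausting $M$, and metrics $\gamma_j$ on $N_j:=\partial K_j$, whose boundary operators satisfy $\dim\ker B_j\le2\nu(M)$.
\end{lem}

\begin{proof}
Let $K$ be a compact domain and $\Omega$ a component of its complement. If $\partial\Omega$ is disconnected, join two of its components by a properly embedded arc in $\overline\Omega$, and add a tubular neighbourhood of the arc to $K$. After smoothing corners, the two boundary components have been replaced by their connected sum, and $\Omega$ is still connected. This holds for $n=2$ as well, since an arc between different boundary circles does not separate.

After finitely many steps every component of the complement has connected boundary. So there is an exhaustion by domains with this property. On each component of $N_j$ take the metric of Theorem \ref{thm:ADH}. Then $\dim\ker B_j=2\sum_\Omega w(\partial\Omega)\le2\nu(M)$.
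\end{proof}

\subsection{An upper bound on the multiplicity}

The next lemma is a form of Voiculescu's lower bound for the quasicentral modulus \cite{Voiculescu}. We include its short proof. For $h\in C_c^\infty(M,\R)$ and a non-negative Schwartz function $\psi$ put
\begin{equation}
t_g(h,\psi):=\tr\big(|dh|^{1/2}\,\psi(D_g)\,|dh|^{1/2}\big),
\end{equation}
which is finite by Lemma \ref{lem:trace}.

\begin{lem}\label{lem:upper}
Let $h_j\in C_c^\infty(M,[0,1])$ be equal to $1$ on $K_j$. Let $\psi_j$ be Schwartz functions with $\psi_j\ge\chi_{(-R,R)}$ on $\R$. Then
\begin{equation}
\int_{-R}^Rm_{D_g}(\lambda)\,d\lambda\le\pi\liminf_{j\to\infty}t_g(h_j,\psi_j).
\end{equation}
\end{lem}

\begin{proof}
Write $D=D_g$ and fix $k\in\N$. For $i\le k$ let $E_i=\{\lambda\in(-R,R):m_D(\lambda)\ge i\}$. There is a reducing subspace on which $D$ is multiplication by $\lambda$ in $\bigoplus_{i\le k}L^2(E_i)$. Its projection $Q$ satisfies $Q\le\chi_{(-R,R)}(D)$.

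Let $Y$ act on each $L^2(E_i)$ by the principal value kernel $(\iu\pi(\lambda-\lambda'))^{-1}$. It is a compression of the Hilbert transform, so $\norm Y\le1$. The operator $\iu[D,Y]$ has the constant kernel $1/\pi$ on each summand. It therefore has finite rank and trace $\pi^{-1}\sum_i|E_i|$.

The operator $Qh_jQ$ is trace class by Lemma \ref{lem:trace}, and $D$ is bounded on $\Ran Q$. Cyclicity of the trace gives
\begin{equation}\label{eq:cyclic}
\tr\big(Qh_jQ\;\iu[D,Y]\big)=-\tr\big(Q\sigma(dh_j)Q\,Y\big).
\end{equation}
Since $h_j\to1$ strongly, the left side tends to $\pi^{-1}\sum_i|E_i|$. We can write $\sigma(dh_j)=|dh_j|^{1/2}v_j|dh_j|^{1/2}$ with $\norm{v_j}\le1$. So the right side is bounded in modulus by $\norm{|dh_j|^{1/2}Q}_{\mathrm{HS}}^2\le t_g(h_j,\psi_j)$. Letting $k\to\infty$ proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}\label{sec:generic}

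The metrics on $M$ form a $G_\delta$ subset of a Fr\'echet space. Fix $x_0\in\operatorname{int}K_1$. A metric is complete if and only if for each $L\in\N$ there is $j$ with $\operatorname{dist}(x_0,N_j)>L$. For fixed $L$ this condition is open. Hence $\mathcal M$ is a $G_\delta$ set too, and so a Baire space.

By part (1) we may assume that $\nu:=\nu(M)$ is finite. For $R,j\in\N$ choose a Schwartz function $\psi_{R,j}\ge\chi_{(-R,R)}$ with compactly supported Fourier transform and $\int\psi_{R,j}\le2R+1/j$. One obtains it by convolving a slightly wider and higher step function with a non-negative approximate identity whose Fourier transform has compact support. Let $\mathcal G_{R,j}$ be the set of $g\in\mathcal M$ for which there is $h\in C_c^\infty(M,[0,1])$, equal to $1$ on $K_j$, with
\begin{equation}\label{eq:G}
\pi\,t_g(h,\psi_{R,j})<\nu\int\psi_{R,j}+\frac1j.
\end{equation}
If $g$ belongs to all these sets, Lemma \ref{lem:upper} gives $\int_{-R}^Rm_{D_g}\le2R\nu$ for all $R$. Together with part (1) this forces $m_{D_g}=\nu$ almost everywhere.

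It remains to show that each $\mathcal G_{R,j}$ is dense and open. Write $\psi=\psi_{R,j}$, and suppose that its Fourier transform is supported in $[-\rho,\rho]$. By finite propagation speed, $t_g(h,\psi)$ depends only on the geometry within distance $\rho$ of $\supp dh$.

\textbf{Density.} Fix $g_0\in\mathcal M$ and a compact set $C$. Choose $l$ so large that $C\cup K_j\subset\operatorname{int}K_l$. Modify $g_0$ in a small collar of $N_l$, disjoint from $C\cup K_j$, so that the new metric $g$ contains the neck
\[
\big([-\rho-2,\rho+2]\times N_l,\ dr^2+\varepsilon^2\gamma_l\big).
\]
The change is compactly supported, so $g$ is complete. Let $h$ be $1$ on the inner side of the neck and $0$ on the outer side. On the neck let it be a monotone function of $r$ with $h'$ supported in $[-1,1]$.

We may compute $t_g(h,\psi)$ on the infinite cylinder. By \eqref{eq:warped}, a Fourier transform in $r$, and $\int|h'|\,dr=1$,
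\begin{equation}
t_g(h,\psi)=\frac1{2\pi}\int_\R\tr\psi\big(k\Gamma+\varepsilon^{-1}B_l\big)\,dk.
\end{equation}
On $\ker B_l$ the operator $k\Gamma+\varepsilon^{-1}B_l$ has eigenvalues $\pm k$. Its other eigenvalues are $\pm(k^2+\mu^2/\varepsilon^2)^{1/2}$, where $\mu$ runs over the positive eigenvalues of $B_l$. These grow at a power rate and $\psi$ decays rapidly, so their total contribution tends to zero as $\varepsilon\to0$. Lemma \ref{lem:cuts} now gives
\[
\lim_{\varepsilon\to0}\pi\,t_g(h,\psi)=\tfrac12\dim\ker B_l\int\psi\le\nu\int\psi .
\]
Thus \eqref{eq:G} holds for small $\varepsilon$, while $g=g_0$ on $C$.

\textbf{Openness.} We show that $t_g(h,\psi)$ is continuous in $g$ for fixed $h$. Let $g_i\to g$ in $\mathcal M$. For large $i$ the $\rho$-neighbourhoods of $\supp dh$ lie in one compact domain. Embed a neighbourhood of this domain in a closed spin manifold, for instance the double of a larger domain, and extend the metrics using a fixed partition of unity. This reduces the claim to a closed manifold.

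There the identification of Bourguignon and Gauduchon \cite{BG} turns the $D_{g_i}$ into operators on a fixed $L^2$-space whose coefficients converge smoothly to those of $D_g$. The identification commutes with multiplication by functions. Since $D_{g_i}-D_g\to0$ in norm from $H^1$ to $L^2$, we have norm resolvent convergence, and so $\psi(D_{g_i})\to\psi(D_g)$ in norm. By the min-max principle, the $k$-th smallest eigenvalue of $|D_{g_i}|$ is at least $ck^{1/n}-C$, uniformly in $i$. Hence the singular values of all $\psi(D_{g_i})$ are dominated by one summable sequence, and the convergence holds in trace norm. Finally $|dh|_{g_i}\to|dh|_g$ uniformly. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:main}(3)}

We use the decomposition principle. If $\norm{(D-\lambda)u}\ge c\norm u$ with $c>0$ for all $u\in C_c^\infty$ supported outside some compact set, then $\lambda\notin\sigma_\ess(D)$. Indeed, a singular Weyl sequence tends to zero in $L^2_{\mathrm{loc}}$ by elliptic regularity and Rellich's theorem, so it can be cut off near the compact set.

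Let $\nu(M)=0$. The operators $B_j$ of Lemma \ref{lem:cuts} are then invertible. Let $\mu_j>0$ be the smallest eigenvalue of $|B_j|$, and put $\mu_0=\mu_1$. Set $X_0=K_1$ and $X_j=\overline{K_{j+1}\setminus K_j}$ for $j\geq1$. Give $X_j$ a metric which is a product near the boundary and induces the metrics of Lemma \ref{lem:cuts} there. Let $\widehat X_j$ be obtained by attaching infinite cylinders.

On these cylinders $D^2=-\partial_r^2+B^2$ is bounded below by a positive constant. By the decomposition principle, $0$ is not in the essential spectrum of the Dirac operator of $\widehat X_j$. We can therefore choose
\begin{equation}
0<\varepsilon_j\le\frac{\min\{\mu_j,\mu_{j+1}\}}{2j+2}
\end{equation}
so small that, after multiplying the metric of $\widehat X_j$ by $\varepsilon_j^2$, its Dirac spectrum lies in
\[
\Sigma_j:=\{0\}\cup\{\lambda:|\lambda|\ge j\}.
\]

Join the rescaled pieces $X_{j-1}$ and $X_j$ by a neck $([0,L_j]\times N_j,\ dr^2+a_j(r)^2\gamma_j)$. Here $a_j$ is monotone, equals $\varepsilon_{j-1}$ on an initial segment of length $j$, equals $\varepsilon_j$ on a final segment of length $j$, and satisfies $|a_j'|\le\mu_j/2$. This is possible for large $L_j$. The result is a metric $g$ on $M$. It is complete because a divergent path crosses infinitely many necks.

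Extend the $j$-th neck to $\R\times N_j$ by continuing $a_j$ as a constant at both ends. Squaring \eqref{eq:warped} gives
\begin{equation}
D^2=-\partial_r^2+a_j^{-2}\big(B_j^2+\iu a_j'\,\Gamma B_j\big)\ge a_j^{-2}\big(B_j^2-|a_j'|\,|B_j|\big)\ge\frac{\mu_j^2}{2\max a_j^2}\ge j^2 .
\end{equation}
So the spectrum of the extended neck lies in $\Sigma_j$ as well.

Choose smooth functions $\chi_\beta$ with $\sum_\beta\chi_\beta^2=1$, one for each piece $X_j$ and one for each neck. We let them vary only on the initial and final segments of the necks, with $\sum_\beta|d\chi_\beta|^2\le C/j^2$ on the $j$-th neck. The support of each $\chi_\beta$ then embeds isometrically in the rescaled $\widehat X_j$ or in the extended neck. Since $\sum_\beta\chi_\beta\,d\chi_\beta=0$, every $u\in C_c^\infty$ satisfies
\begin{equation}
\norm{(D_g-\lambda)u}^2=\sum_\beta\norm{(D_g-\lambda)\chi_\beta u}^2-\sum_\beta\norm{\,|d\chi_\beta|\,u}^2.
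\end{equation}
Fix $\lambda\ne0$. For $j\ge2|\lambda|$ its distance to $\Sigma_j$ is $|\lambda|$. If $u$ is supported beyond the $j$-th neck, the right side is therefore at least $(\lambda^2-C/j^2)\norm u^2$. Taking $j$ large, we conclude that $\lambda\notin\sigma_\ess(D_g)$. \hfill\qedsymbol

\section{Proof of the index theorem at almost every energy}

We return to the setting of Section \ref{sec:channels} and prove Theorem \ref{thm:channels}.

\subsection{Wold decompositions and channels of a unitary}

Let $U$ be a unitary and $P$ a projection on a separable Hilbert space $\caH$, such that $A=UPU^*-P$ is trace class. Put
\begin{equation}
a_\pm:=\dim\ker(A\mp1),\qquad a:=a_--a_+.
\end{equation}
We call the pair $(U,P)$ \textbf{symmetric} if an anti-unitary $\tau$ is given with $\tau^2=-1$, $\tau U\tau^*=U^*$ and $\tau P\tau^*=P$. The \textbf{right mover} is the pair on $\ell^2(\Z)$ consisting of the shift $\delta_x\mapsto\delta_{x+1}$ and the projection onto $\{x\ge1\}$. The \textbf{left mover} has the inverse shift and the same projection.

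We use the following two results. The description of $P$ and $\tau$ on the shift summands is part of the constructions that prove them.

\begin{thm}[{\cite[Theorem 2.1]{ABJ}, \cite{BC}}]\label{thm:wold}
In each of the following cases there are a unitary $W$ with $U-W$ trace class and a decomposition $\caH=\caH_1\oplus\caH_0$ that reduces $W$ and $P$, such that $[W,P]=0$ on $\caH_0$.
\begin{enumerate}
\item If $a\ne0$, then on $\caH_1$ the pair $(W,P)$ is a direct sum of $|a|$ right movers for $a>0$, and of $|a|$ left movers for $a<0$.
\item If $(U,P)$ is symmetric, then $\tau W\tau^*=W^*$ and $\tau\caH_0=\caH_0$. If $a_+$ is even, then $\caH_1=0$. If $a_+$ is odd, then on $\caH_1$ the pair $(W,P)$ is the direct sum of one right mover and one left mover.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:unitary}
The limits $P^\pm(U)=\slim_{k\to\pm\infty}U^{-k}PU^kP_\ac(U)$ exist and are projections commuting with $U$. Let $n^\pm$ be the multiplicity functions of $U$ on their ranges. Then almost everywhere on the unit circle
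\[
n^\pm=k_0+\max\{\pm a,0\}
\]
for a function $k_0$ with values in $\N_0\cup\{\infty\}$. If $(U,P)$ is symmetric, then $n^+=n^-$ is almost everywhere infinite or congruent to $a_+$ modulo $2$.
\end{prop}

\begin{proof}
Let $W$ be as in either case of Theorem \ref{thm:wold}. The limits $P^\pm(W)$ are explicit. On a right mover $P^+(W)=1$ and $P^-(W)=0$, and on a left mover it is the other way round. On $\caH_0$ both equal $PP_\ac(W)$.

By the Birman--Krein theorem \cite{BirmanKrein}, the wave operators $\Lambda_\pm=\slim_{k\to\pm\infty}U^{-k}W^kP_\ac(W)$ exist, map $\caH_\ac(W)$ unitarily onto $\caH_\ac(U)$, and intertwine $W$ with $U$. For $u\in\caH_\ac(W)$ we have $U^k\Lambda_\pm u-W^ku\to0$ as $k\to\pm\infty$. It follows that
\begin{equation}
\lim_{k\to\pm\infty}U^{-k}PU^k\Lambda_\pm u=\lim_{k\to\pm\infty}U^{-k}W^k\,\big(W^{-k}PW^ku\big)=\Lambda_\pm P^\pm(W)u .
\end{equation}
Thus $P^\pm(U)=\Lambda_\pm P^\pm(W)\Lambda_\pm^*$, and $n^\pm$ may be computed from $W$.

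Let $k_0$ be the absolutely continuous multiplicity of $W$ on $P\caH_0$. A shift has simple Lebesgue spectrum. So $n^+$ is $k_0$ plus the number of right movers, and $n^-$ is $k_0$ plus the number of left movers. This proves the first claim for $a\ne0$. If $a=0$, add a right mover to $(U,P)$. The new pair has $a=1$, whence $n^++1=n^-+1$.

In the symmetric case $\tau$ preserves $P\caH_0$. By Lemma \ref{lem:kramers}, $k_0$ is even or infinite almost everywhere, and the second claim follows.
\end{proof}

\subsection{The index of a lead}

A \textbf{switch function} is a smooth non-increasing function $\theta:\R\to[0,1]$ that equals $1$ near $-\infty$ and $0$ near $+\infty$. Given a lead $\Omega$, we consider
\begin{equation}\label{eq:U}
U=\ed^{2\pi\iu\theta(D)},\qquad P=P_\Omega .
\end{equation}
Then $U-1=\varphi(D)$ with $\varphi\in C_c^\infty(\R)$. Choose a smooth function $h$ that agrees with the indicator function of $\Omega$ outside a compact set. By Lemma \ref{lem:trace}, the commutator
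\begin{equation}\label{eq:commutator}
[\varphi(D),P]=[\varphi(D),h]+[\varphi(D),P-h]
\end{equation}
is trace class, and hence so is $A$. If $D$ has an odd time-reversal symmetry, then $(U,P)$ is symmetric.

The integer part of the next proposition is Roe's theorem \cite{Roe}. We prove both parts at once by Higson's method of cutting and pasting \cite{Higson}.

\begin{prop}\label{prop:index}
For the pair \eqref{eq:U} we have $a=\ind(\Omega)$. If $D$ has an odd time-reversal symmetry, then $a_+\equiv\ind_2(\Omega)\bmod2$.
\end{prop}

\begin{proof}
The operator $F=1+P(U-1)P$ is Fredholm. We have $\ker(A-1)=U\ker F$ and $\ker(A+1)=\ker F^*$, so $-a$ is the index of $F$.

In the symmetric case $\tau F\tau^*=F^*$, and so $a_+=a_-$. Within the class of Fredholm operators with this symmetry, $\dim\ker F\bmod2$ is invariant under compact perturbations and norm continuous deformations \cite{AtiyahSinger,SchulzBaldes}.

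Let $I(D,\Omega)$ denote $a\in\Z$ in the general case and $a_+\in\Z_2$ in the symmetric case. It has three properties.
\begin{itemize}
\item[(a)] It does not depend on $\theta$, because convex combinations of switch functions give a norm continuous family $F$. It is also unchanged if $\Omega$ is modified inside a compact set, because $F$ then changes by a compact operator by Lemma \ref{lem:trace}.
\item[(b)] We have $I(D,M\setminus\overline\Omega)=-I(D,\Omega)$, because replacing $P$ by $1-P$ interchanges $a_+$ and $a_-$.
\item[(c)] Suppose that $D'$ is of Dirac type on a complete manifold $M'$, and that all data of $D$ and $D'$ are identified on a neighbourhood of $\overline\Omega$. Then $I(D,\Omega)=I(D',\Omega)$. To see this, let $J$ be multiplication by a smooth function which is $1$ on $\overline\Omega$ and vanishes outside the union of $\Omega$ with a small collar. By Lemma \ref{lem:trace}, the operator $P\varphi(D')P-P\varphi(D)P=P(\varphi(D')J-J\varphi(D))P$ is compact.
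\end{itemize}

\textbf{Reduction to a cylinder.} In a normal collar $(-2\varepsilon,2\varepsilon)\times N$ the metric is $dr^2+\gamma_r$. Choose a unitary connection on $S$ over the collar for which $\sigma(dr)$ and $\tau$ are parallel. It is obtained by averaging any unitary connection over conjugation by these two maps. We trivialise $S$ by parallel transport in $r$ and absorb the volume density. Then
\[
D=-\iu\Gamma\partial_r+B(r),
\]
where $\Gamma$ and $\tau$ do not depend on $r$. The $B(r)$ are symmetric Dirac type operators on $(N,\gamma_r)$ that commute with $\tau$, and their symbols anticommute with $\Gamma$. The difference $B-B(0)$ has order zero.

Let $\zeta:(-\infty,2\varepsilon)\to(-2\varepsilon,2\varepsilon)$ be smooth, with $\zeta(r)=r$ for $r\ge-\varepsilon/2$ and $\zeta(r)=0$ for $r\le-\varepsilon$. Let $\kappa$ be smooth and real, with $\kappa(r)=0$ for $r\ge-\varepsilon$ and $\kappa(r)=1$ for $r\le-2\varepsilon$. Form $M'$ by attaching $(-\infty,0]\times N$ to $\Omega$, with the metric $dr^2+\gamma_{\zeta(r)}$ and the operator
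\begin{equation}
D'=-\iu\Gamma\partial_r+B(\zeta(r))+\kappa(r)\big(B-B(0)\big).
\end{equation}
Then $M'$ is complete, and $D'$ is of Dirac type and commutes with $\tau$. It agrees with $D$ near $\overline\Omega$. For $r<-2\varepsilon$ it agrees with the operator $D_0=-\iu\Gamma\partial_r+B$ on $\R\times N$. Properties (a), (b) and (c) give
\[
I(D,\Omega)=I(D',\Omega)=-I(D',\{r<-3\varepsilon\})=-I(D_0,\{r<-3\varepsilon\})=I(D_0,\{r>0\}).
\]

\textbf{The cylinder.} Let $\mu$ be the smallest positive eigenvalue of $|B|$, and choose $\theta$ with $\theta'$ supported in $(-\mu,\mu)$. The splitting into $\ker B$ and its orthogonal complement reduces $D_0$ and $P$. On the complement $D_0^2=-\partial_r^2+B^2\ge\mu^2$, so $U=1$ there.

On $L^2(\R)\otimes\ker B$ the operator $D_0$ consists of $p$ copies of $-\iu\partial_r$ and $q$ copies of $\iu\partial_r$. The compressions of $U$ to $L^2(0,\infty)$ are the scalar Wiener--Hopf operators with symbols $\ed^{2\pi\iu\theta(k)}$ and $\ed^{2\pi\iu\theta(-k)}$. The first symbol is homotopic to $(k+\iu)/(k-\iu)$, whose Wiener--Hopf operator is a unilateral shift. So the first operator has index $-1$, and the second has index $+1$. A Fredholm scalar Wiener--Hopf operator has trivial kernel or trivial cokernel, by Coburn's lemma \cite{Douglas}. Therefore $a_-=p$ and $a_+=q$ on the cylinder. Since $p=q$ in the symmetric case, both claims follow.
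\end{proof}

\subsection{Asymptotic projections}

\begin{lem}\label{lem:asymptotic}
The limits \eqref{eq:asymptotic} exist and are projections commuting with $D$. If $\Omega_1,\dots,\Omega_l$ are the components of the complement of a compact domain, then $\sum_iP^\pm_{\Omega_i}=P_\ac(D)$.
\end{lem}

\begin{proof}
Let $u\in\caH_\ac(D)$ have compact spectral support. Choose a real $\varphi\in C_c^\infty(\R)$ equal to $1$ on this support, and choose $h$ as in \eqref{eq:commutator}. For $J=\varphi(D)h\varphi(D)$ the commutator $[D,J]=-\iu\varphi(D)\sigma(dh)\varphi(D)$ is trace class by Lemma \ref{lem:trace}. Pearson's theorem \cite[Theorem XI.7]{RS3} states that $\ed^{\iu tD}J\ed^{-\iu tD}P_\ac(D)$ then converges strongly as $t\to\pm\infty$.

The operator $J-P_\Omega\varphi(D)^2$ is compact by Lemma \ref{lem:trace}, and $\ed^{-\iu tD}u\to0$ weakly. So $\ed^{\iu tD}P_\Omega\ed^{-\iu tD}u$ converges, and by density the limits \eqref{eq:asymptotic} exist. They commute with $\ed^{\iu tD}$ and hence preserve $\caH_\ac(D)$. On this subspace they are strong limits of projections, so they are projections.

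For a compact domain $K$ the operator $\chi_K\varphi(D)$ is compact, so $\chi_K\ed^{-\iu tD}u\to0$. This gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:channels}}

Projections whose sum is a projection are mutually orthogonal. Hence \eqref{eq:sum} follows from Lemma \ref{lem:asymptotic}.

Fix $R>0$ and choose a switch function with $\theta(\lambda)=\frac12-\frac{\lambda}{4R}$ on $[-R,R]$. By monotonicity, $\ed^{2\pi\iu\theta(\lambda)}$ has negative real part exactly when $|\lambda|<R$. So the spectral subspace of $U$ for the open left half circle is $\Ran\chi_{(-R,R)}(D)$, and on this subspace
\begin{equation}
U=-\ed^{-\iu\pi D/(2R)}.
\end{equation}
In particular the absolutely continuous subspaces of $U$ and $D$ coincide there. The limits defining $P^\pm(U)$ on this subspace are the limits \eqref{eq:asymptotic} along the times $t=\pi k/(2R)$, so $P^\pm(U)=P^\pm_\Omega$ on it.

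The map $\lambda\mapsto-\ed^{-\iu\pi\lambda/(2R)}$ is a diffeomorphism from $(-R,R)$ onto the half circle. It therefore carries $n^\pm_\Omega$ to the multiplicity functions $n^\pm$ of Proposition \ref{prop:unitary}. By Proposition \ref{prop:index} we have $a=\ind(\Omega)$, and in the symmetric case $a_+\equiv\ind_2(\Omega)$. Proposition \ref{prop:unitary} now gives (1) and (2) for almost every $\lambda\in(-R,R)$. Since $R$ is arbitrary, the theorem follows. \hfill\qedsymbol

\appendix

\section{Kramers degeneracy of the continuous spectrum}

\begin{lem}\label{lem:kramers}
Let $W$ be a unitary on a separable Hilbert space, and let $\tau$ be anti-unitary with $\tau^2=-1$ and $\tau W\tau^*=W^*$. Then $W$ is unitarily equivalent to $W'\oplus W'$ for some unitary $W'$. In particular, its absolutely continuous multiplicity is even or infinite almost everywhere.
\end{lem}

\begin{proof}
By anti-linearity, $\tau$ commutes with every spectral projection $\chi_E(W)$. Since $\tau^2=-1$, we have $\langle\tau v,v\rangle=0$ for all $v$. Taking $v=\chi_E(W)u$ gives $\langle\tau u,\chi_E(W)u\rangle=0$ for all Borel sets $E$.

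So the cyclic subspaces of $u$ and $\tau u$ are orthogonal, and the two vectors have the same spectral measure. The sum of these subspaces reduces both $W$ and $\tau$. A maximal orthogonal family of such sums spans the whole space.
\end{proof}

\section{Trace class lemma}

\begin{lem}\label{lem:trace}
Let $D$ and $D'$ be of Dirac type on complete manifolds $M$ and $M'$.
\begin{enumerate}
\item Let $b$ be a bounded, compactly supported bundle endomorphism, and let $\varphi$ be a bounded Borel function of rapid decay. Then $b\,\varphi(D)$ and $\varphi(D)\,b$ are trace class.
\item Let $\chi$ be a bounded smooth function with $d\chi$ compactly supported. Suppose that its support is closed in both $M$ and $M'$, and lies in an open set on which the data of $D$ and $D'$ are identified. Let $J$ be multiplication by $\chi$, viewed as a map from sections over $M$ to sections over $M'$. Then $\varphi(D')J-J\varphi(D)$ is trace class for all $\varphi\in C_c^\infty(\R)$.
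\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $\varphi(D)$ maps $L^2$ boundedly into the domain of $D^k$ for every $k$. By interior elliptic regularity it maps boundedly into $H^k$ of a compact domain containing $\supp b$. For $k>\dim M$ the embedding of this space in $L^2$ is trace class. Taking adjoints gives the other order.

(2) The operator $C=D'J-JD=-\iu\sigma(d\chi)$ is bounded and compactly supported. Write $X(\varphi)=\varphi(D')J-J\varphi(D)$ and $\varphi(\lambda)=\int\hat\varphi(t)\ed^{\iu t\lambda}dt$. Duhamel's formula gives
\begin{equation}
X(\varphi)=\iu\int_\R\hat\varphi(t)\int_0^t\ed^{\iu sD'}\,C\,\ed^{\iu(t-s)D}\,ds\,dt .
\end{equation}
Choose $\varphi_1\in C_c^\infty(\R)$ equal to $1$ on $\supp\varphi$. Then
\[
X(\varphi)=X(\varphi\varphi_1)=\varphi(D')X(\varphi_1)+X(\varphi)\varphi_1(D).
\]
By (1), the operators $\varphi(D')C$ and $C\varphi_1(D)$ are trace class. The two terms on the right therefore have trace norms at most $\norm{\varphi(D')C}_1\int|t\hat\varphi_1(t)|\,dt$ and $\norm{C\varphi_1(D)}_1\int|t\hat\varphi(t)|\,dt$.
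\end{proof}

\end{document}
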